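\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A_s}
\newcommand{\B}{\mathcal B}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\textbf{Best Constants for Remainder Terms of Sobolev-type Inequalities on the Line and the Heisenberg Group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the best constant in the Bianchi-Egnell stability inequality for the fractional Sobolev inequality on the line. For every order $0<s<1$ it equals $2s/(3+s)$ and is not attained. This proves a conjecture of K\"onig. We also find the best stability constants for the Hardy-Littlewood-Sobolev and conformal logarithmic Sobolev inequalities in dimension one, and for the trace inequality from the Heisenberg group to its center. For the Sobolev inequality on the Heisenberg group itself, we show that the local constant of Liu and Zhang is never the global one. Finally, on every real and complex sphere, we determine the best constant comparing the remainders of the Beckner-Onofri and logarithmic Hardy-Littlewood-Sobolev inequalities.
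\end{abstract}

\section{Introduction}
This paper is about the best constants in remainder estimates for conformally invariant Sobolev-type inequalities. Such estimates answer a question of Brezis and Lieb \cite{BL}. They are available on Euclidean spaces and on Heisenberg groups, but the value of the best constant has remained unknown.

Let $0<s<n$ and $q=\frac{2n}{n-s}$. Lieb \cite{Lieb} found the best constant $C$ and the set $\M$ of extremizers for the inequality $\norm f_{\dot H^{s/2}}^2\ge C\norm f_{L^q}^2$ on $\R^n$. Bianchi and Egnell \cite{BE} for $s=2$, and Chen, Frank and Weth \cite{CFW} for all $s$, proved that
\begin{equation}\label{be}
\norm f_{\dot H^{s/2}}^2-C\norm f_{L^q}^2\ \ge\ \alpha\inf_{g\in\M}\norm{f-g}_{\dot H^{s/2}}^2
\end{equation}
for some $\alpha>0$. From now on $\alpha$ is the largest such constant. The original proofs use compactness and give no lower bound for it. Explicit lower bounds, of the right order in large dimensions, are due to Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} and to Chen, Lu and Tang \cite{CLT1,CLT2}. Linearization at $\M$ gives the upper bound $\alpha\le\frac{2s}{n+2+s}$, which we call the \emph{local constant}. For $n\ge2$, K\"onig showed that this bound is strict \cite{K1} and that $\alpha$ is attained \cite{K2}. For $n=1$ he discovered that \eqref{be} holds with the local constant in a neighborhood of $\M$. He conjectured that in this dimension $\alpha$ is the local constant and has no minimizer \cite{K3}. To our knowledge $\alpha$ has not been computed for any $n$ and any $0<s<n$. (For certain reverse inequalities, with $s>n+2$, see \cite{K4}.)

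On the Heisenberg group $\Hn$, of homogeneous dimension $Q=2n+2$, the sharp Sobolev inequalities are due to Frank and Lieb \cite{FL}. Liu and Zhang \cite{LZ} proved the analogue of \eqref{be} and computed the local constant $\frac{2s}{Q+4+s}$. For $s=2$, minimizers are studied in \cite{TZZ} and lower bounds in \cite{CLTW}. Following Dolbeault and Jankowiak \cite{DJ}, Liu and Zhang also bounded the Sobolev remainder from below by the dual Hardy-Littlewood-Sobolev remainder, including the limit case $s=Q$. The Euclidean version for all orders is in \cite{JN}. In each of these papers the best constant in the comparison was left open.

Our main result is that
\[\alpha=\frac{2s}{3+s}\qquad\text{on }\R,\text{ for all }0<s<1,\]
and that there is no minimizer. The same argument gives sharp remainders for the dual inequality and for the limit $s=0$. On $\Hn$ we prove that $\alpha$ is strictly below the local constant for every $n$ and $s$. So among Euclidean spaces and Heisenberg groups, the local constant is sharp only on the line. For the comparison of dual remainders, we prove the strict improvement expected in \cite{LZ} when $s<Q$, and we find the exact constant when $s=Q$. We do not determine $\alpha$ in the higher dimensional cases, nor the comparison constant for $s<Q$.

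The proof of the main result takes place on the circle and does not separate functions near $\M$ from those far away. A conformal map makes the four quarters of the circle carry equal shares of $\int|f|^q$. Each quarter, reflected and stretched, gives a new function on the circle, to which we apply Lieb's inequality. Neumann bracketing then yields a Sobolev inequality for $f$ \emph{with all frequencies halved}. This gains the desired factor at frequency two, more at higher frequencies, and slightly less at frequency one. The loss at frequency one is recovered from a gradient estimate for the Poisson transform of $f$ on the hyperbolic plane.

Bisecting mass and reflecting is an idea from Frank and Lieb's work on inversion positivity \cite{FL0}. The inequality with halved frequencies is a fractional relative of the improved Lebedev-Milin inequality of Osgood, Phillips and Sarnak \cite{OPS}, which corresponds to $s=1$. The gradient estimate uses the maximum principle in the manner of Li and Yau \cite{LY}.

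\section{Sobolev and Hardy-Littlewood-Sobolev Inequalities}
All functions are real-valued. Integrals over a sphere are taken with respect to the uniform \emph{probability} measure, and $|\cdot|_q$ is the $L^q$ norm. We put $Q=1$ for the line and $Q=2n+2$ for $\Hn$, $n\ge1$, and
\[0<s<Q,\qquad q=\frac{2Q}{Q-s},\qquad p=\frac{2Q}{Q+s}.\]

\emph{The Spheres.} The Cayley transform carries $\R$ and $\Hn$ to the unit sphere of $\mathbb C^N$, where $N=1$ and $N=n+1$ respectively. The Jacobians of the conformal maps of this sphere are the probability densities
\[J_\xi(\zeta)=\Big(\frac{1-|\xi|^2}{|1-\xi\cdot\bar\zeta|^2}\Big)^N,\qquad \xi\in\mathbb C^N,\ |\xi|<1 .\]
Up to a constant factor the Sobolev norm becomes $\norm f_*^2=\int f\A f$, where $\A$ is the intertwining operator, normalized by $\A1=1$. We write $H^*$ for the corresponding space, and $\norm g_{-*}^2=\int g\A^{-1}g$. On the circle,
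\begin{equation}\label{lambda}
\norm f_*^2=\sum_{k\in\mathbb Z}\lambda(|k|)\,|\hat f(k)|^2,\qquad
\lambda(x)=\frac{\Gamma(x+\frac{1+s}2)\,\Gamma(\frac{1-s}2)}{\Gamma(x+\frac{1-s}2)\,\Gamma(\frac{1+s}2)}\quad(x\ge0).
\end{equation}
On $\Sp^{2n+1}$, the eigenvalue of $\A$ on the bispherical harmonics $\mathcal H_{j,k}$ is $\mu_j\mu_k$, where, in terms of rising factorials,
\begin{equation}\label{mu}
\mu_j=\frac{(B)_j}{(A)_j},\qquad A=\frac{Q-s}4,\quad B=\frac{Q+s}4 .
\end{equation}

\emph{Fractional Sobolev Inequality.} In this normalization the sharp fractional Sobolev (FS) and Hardy-Littlewood-Sobolev (HLS) inequalities of \cite{Lieb,FL} read
\begin{equation}\label{sharp}
|f|_q\le\norm f_*,\qquad \norm g_{-*}\le|g|_p .
\end{equation}
Equality holds exactly on $\M=\{cJ_\xi^{1/q}\}$ and $\M_-=\{cJ_\xi^{1/p}\}$ respectively, where $c\in\R$ and $|\xi|<1$. Moreover $\A J_\xi^{1/q}=J_\xi^{1/p}$. A conformal map $\tau$ with Jacobian $J$ acts by $f\mapsto J^{1/q}f\circ\tau$ and $g\mapsto J^{1/p}g\circ\tau$. These actions preserve the norms in \eqref{sharp} and the sets of extremizers. Let $d(f,\M)$ be the distance in the norm $\norm\cdot_*$.

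\begin{thm}[Sharp stability for FS]\label{t-fs}
On the circle, for $0<s<1$ and all $f\in H^*$,
\begin{equation}\label{main}
\norm f_*^2-|f|_q^2\ \ge\ \frac{2s}{3+s}\,d^2(f,\M).
\end{equation}
The constant is best possible, and the inequality is strict unless $f\in\M$.
\end{thm}
Transported to the line, this says that for all $f\in\dot H^{s/2}(\R)$,
\[\norm{(-\Delta)^{s/4}f}_{L^2}^2-(2\pi)^s\frac{\Gamma(\frac{1+s}2)}{\Gamma(\frac{1-s}2)}\norm f_{L^q}^2
\ \ge\ \frac{2s}{3+s}\,\inf_g\norm{(-\Delta)^{s/4}(f-g)}_{L^2}^2,\]
where $g$ runs over the functions $c\,(\delta^2+|x-x_0|^2)^{-(1-s)/2}$.

\emph{Hardy-Littlewood-Sobolev Inequality.} Here we measure the distance $d_-(g,\M_-)$ in the norm $\norm\cdot_{-*}$, that is, by the Riesz energy.

\begin{thm}[Sharp stability for HLS]\label{t-hls}
On the circle, for $0<s<1$ and all $g\in L^p$,
\[|g|_p^2-\norm g_{-*}^2\ \ge\ \frac{2s}{3-s}\,d_-^2(g,\M_-).\]
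The constant is best possible, and the inequality is strict unless $g\in\M_-$.
\end{thm}

\emph{The Heisenberg Group.} On $\Sp^n$ with $n\ge2$, the strict inequality of \cite{K1} comes from a cubic term in the expansion at a constant function. On $\Sp^{2n+1}$ the circle action makes that term vanish, as it does on $\Sp^1$. One might therefore expect Theorem \ref{t-fs} to extend to $\Hn$. It does not.

\begin{thm}[The local constant is not sharp on $\Hn$]\label{t-heis}
For $n\ge1$ and $0<s<Q$, on $\Sp^{2n+1}$,
\[\inf_{f\in H^*\setminus\M}\frac{\norm f_*^2-|f|_q^2}{d^2(f,\M)}<\frac{2s}{Q+4+s}.\]
\end{thm}
For $s=2$ compare \cite{TZZ}. Theorem \ref{t-fs} does give a sharp remainder on $\Hn$ for traces on the center. Write $u=(z,t)\in\mathbb C^n\times\R$ and $|u|=(|z|^4+t^2)^{1/4}$. The conformally invariant Sobolev space $H^{s/2}$ on the group has norm $\norm f_{s/2}^2=\int f\mathcal L_sf$, where $\mathcal L_s^{-1}$ is convolution with a positive multiple of $|u|^{s-Q}$; see \cite{LZ}. For sharp trace inequalities in this setting see \cite{YY}.

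\begin{cor}[Sharp stability for the trace on the center]\label{c-trace}
Let $Q-2<s<Q$, and let $C_{tr}$ and $\M_{tr}$ be the best constant and the set of extremizers for $\norm f_{s/2}^2\ge C_{tr}\norm{f(0,\cdot)}^2_{L^{4/(Q-s)}(\R)}$. Then
\[\norm f_{s/2}^2-C_{tr}\norm{f(0,\cdot)}^2_{L^{4/(Q-s)}(\R)}\ \ge\ \frac{2(s-2n)}{s-2n+6}\,\inf_{g\in\M_{tr}}\norm{f-g}_{s/2}^2\]
for all $f\in H^{s/2}$, and the constant is best possible.
\end{cor}

\emph{Comparison of the Two Remainders.} On $\Sp^{2n+1}$ put
\begin{equation}\label{kappa}
\kappa=\inf\Big\{\frac{\norm f_*^2-1}{1-\norm{f^{q-1}}_{-*}^2}:\ 0\le f\in H^*\setminus\M,\ |f|_q=1\Big\}.
\end{equation}
This is $C_{sharp}/C$ in the notation of \cite{LZ}. It is shown there that $1\le\kappa\le\frac{Q+4+s}{Q+4-s}$, and the first inequality is expected to be strict. Both are.

\begin{thm}[Dual remainders]\label{t-dual}
For $n\ge1$ and $0<s<Q$,
\[1<\kappa\le2^{s/Q}<\frac{Q+4+s}{Q+4-s}.\]
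\end{thm}

\section{Limit Cases --- Logarithmic Sobolev, Beckner-Onofri and Logarithmic HLS Inequalities}
\emph{Logarithmic Sobolev Inequality.} Differentiating the FS inequality at $s=0$ gives Beckner's conformal logarithmic Sobolev inequality \cite{B97}. Its stability is studied in \cite{CLT0,CW}. On the circle it involves the multiplier $\ell_k=\sum_{j=1}^{|k|}\frac2{2j-1}$.

\begin{thm}[Sharp stability for log-Sobolev]\label{t-log}
If $f\in L^2(\Sp^1)$ and $\sum_k\ell_k|\hat f(k)|^2<\infty$, then
\[\sum_{k\in\mathbb Z}\ell_k|\hat f(k)|^2-\int f^2\log\frac{f^2}{|f|_2^2}\ \ge\ \frac23\,\inf_{c,\xi}\big|f-cJ_\xi^{1/2}\big|_2^2 ,\]
and the constant $\frac23$ is best possible.
\end{thm}

\emph{Beckner-Onofri and Logarithmic HLS Inequalities.} At the other endpoint we treat real and complex spheres together. Put
\[N=n,\ \ D(\zeta,\eta)=|\zeta-\eta|\ \text{ on }\Sp^n;\qquad N=n+1,\ \ D(\zeta,\eta)=|1-\zeta\cdot\bar\eta|\ \text{ on }\Sp^{2n+1}.\]
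In both cases the conformal Jacobians are $J_\xi=(1-|\xi|^2)^ND(\cdot,\xi)^{-2N}$. Let $\B$ act by $j(j+1)\cdots(j+N-1)/N!$ on spherical harmonics of degree $j$ in the real case, and on $\mathcal H_{j,0}+\mathcal H_{0,j}$ in the complex case. We call $f$ \emph{admissible} if $\int f\B f<\infty$ and, in the complex case, $f$ is CR-pluriharmonic. For admissible $f$ and probability densities $\rho,\rho'$, set
\begin{gather*}
R_{BO}(f)=\frac12\int f\B f+\int f-\log\int e^f,\qquad R_{LH}(\rho)=\int\rho\log\rho-\mathcal E(\rho,\rho),\\
\mathcal E(\rho,\rho')=N\iint\log\frac1{D(\zeta,\eta)}\,\big(\rho(\zeta)\rho'(\eta)-1\big).
\end{gather*}
The Beckner-Onofri (BO) and logarithmic HLS inequalities state that $R_{BO}\ge0$ and $R_{LH}\ge0$, and one has $R_{BO}(c+\log J_\xi)=0$; see \cite{B93,CL,BFM}.

\emph{Comparison of the Two Remainders.} By \cite{DJ,JN,LZ}, $R_{BO}(f)\ge R_{LH}(e^f)$ whenever $f$ is admissible and $\int e^f=1$. Linearization shows that the best factor on the right is at most $N+1$. In fact no improvement is possible, in contrast with Theorem \ref{t-dual}.

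\begin{thm}[Sharp dual inequality for BO and log-HLS]\label{t-end}
On $\Sp^n$ and on $\Sp^{2n+1}$, for every $n\ge1$, the largest constant $\kappa_0$ such that
\[R_{BO}(f)\ge\kappa_0\,R_{LH}(e^f)\quad\text{for all admissible $f$ with }\int e^f=1\]
is $\kappa_0=1$.
\end{thm}

\section{Proof of Main Results}
For $f\in L^q$ define the Poisson transform and its supremum,
\[u_f(\xi)=\int fJ_\xi^{1/p},\qquad m(f)=\sup_{|\xi|<1}|u_f(\xi)|.\]
The function $J_\xi^{1/q}$ is a unit vector in $H^*$, and its inner product with $f\in H^*$ is $u_f(\xi)$. Hence, as in \cite{DEFFL,K2},
\begin{equation}\label{dist}
d^2(f,\M)=\norm f_*^2-m(f)^2 .
\end{equation}

\subsection{Proof of Sharp FS Stability}
We call a nonnegative integrable function on the circle \emph{balanced} if it has the same integral over the four arcs $[\frac{j\pi}2,\frac{(j+1)\pi}2]$, $j=0,1,2,3$.

\begin{pro}[Halving the frequencies]\label{p-half}
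Let $f\in H^*$ and $g\in L^p$. If $|f|^q$ and $|g|^p$ are balanced, then
\begin{equation}\label{half}
|f|_q^2\le\sum_{k\in\mathbb Z}\lambda\big(\tfrac{|k|}2\big)|\hat f(k)|^2,\qquad
\sum_{k\in\mathbb Z}\frac{|\hat g(k)|^2}{\lambda(|k|/2)}\le|g|_p^2 .
\end{equation}
\end{pro}
\begin{proof}
For $h\in L^1(\Sp^1)$ define four functions on the circle by
\[h_j(\theta)=h\Big(\frac{j\pi+|\theta|}2\Big),\qquad-\pi\le\theta\le\pi,\quad j=0,1,2,3 .\]
The mean of $h_j$ is the mean of $h$ over the $j$-th arc. We look for multipliers $\phi$ such that
\begin{equation}\label{brack}
\sum_k\phi\big(\tfrac{|k|}2\big)|\hat h(k)|^2\le\frac14\sum_{j=0}^3\sum_k\phi(|k|)\,|\hat h_j(k)|^2 .
\end{equation}

First let $\phi(x)=(x^2+t^2)^{-1}$ with $t>0$. The left side of \eqref{brack} is the supremum over $v\in H^1(\Sp^1)$ of
\[\int\Big(2hv-\frac14(v')^2-t^2v^2\Big)=\frac14\sum_{j=0}^3\int\big(2h_jv_j-(v_j')^2-t^2v_j^2\big).\]
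Each $v_j$ belongs to $H^1(\Sp^1)$, so the $j$-th integral on the right is at most $\sum_k|\hat h_j(k)|^2/(k^2+t^2)$. This proves \eqref{brack} for this $\phi$. Since
\[\frac1{x+c}=\frac2\pi\int_0^\infty\frac{t^2}{t^2+c^2}\,\frac{dt}{x^2+t^2}\qquad(x\ge0,\ c>0),\]
it also holds for $\phi(x)=(x+c)^{-1}$.

Put $a=\frac{1-s}2$ and $b=\frac{1+s}2$. There are constants $C_1,C_2>0$ with
\[\frac1{\lambda(x)}=C_1\int_0^1t^{x+a-1}(1-t)^{s-1}dt,\qquad
\lambda(x)=1+C_2\int_0^1(1-t^x)\,t^{b-1}(1-t)^{-1-s}dt .\]
The first formula is Euler's beta integral. The second follows by continuing the integral for $\mathrm B(b,w)-\mathrm B(x+b,w)$ analytically to $w=-s$, and using $\Gamma(-s)<0$. The Taylor coefficients of $(1-t)^{s-1}$ and $(1-t)^{-1-s}$ are positive. So there are $c_i,c_i'>0$ with
\[\frac1{\lambda(x)}=\sum_{i\ge0}\frac{c_i}{x+a+i},\qquad
\lambda(x)=1+\sum_{i\ge0}c_i'\Big(\frac1{b+i}-\frac1{x+b+i}\Big).\]
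For $h\in L^2$ and constant $\phi$, \eqref{brack} is an equality. By monotone convergence, \eqref{brack} therefore holds for $\phi=1/\lambda$, and it holds reversed for $\phi=\lambda$ and $h\in L^2$. That is,
\[\frac14\sum_j\norm{f_j}_*^2\le\sum_k\lambda\big(\tfrac{|k|}2\big)|\hat f(k)|^2,\qquad
\sum_k\frac{|\hat g(k)|^2}{\lambda(|k|/2)}\le\frac14\sum_j\norm{g_j}_{-*}^2 .\]
The hypothesis says that $|f_j|_q=|f|_q$ and $|g_j|_p=|g|_p$ for all $j$. Now apply \eqref{sharp} to each $f_j$ and $g_j$.
\end{proof}

The conformal group of the circle has three parameters, just enough to meet the three balancing conditions.

\begin{lem}[Balancing]\label{l-bal}
For every probability density $\rho$ on the circle there is a conformal map $\tau$ such that $|\tau'|\,\rho\circ\tau$ is balanced.
\end{lem}
\begin{proof}
Suppose first that $\rho>0$. Parametrize the circle by $\rho$-mass, through a homeomorphism $x:\R/\mathbb Z\to\Sp^1\subset\mathbb C$. With $x_j=x(t+j/4)$ put
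\[X(t)=\frac{|x_0-x_1|\,|x_2-x_3|}{|x_1-x_2|\,|x_3-x_0|}.\]
This function is continuous and $X(t+\frac14)=1/X(t)$, so $X(t)=1$ for some $t$. We obtain four cyclically ordered points with $X=1$ that bound arcs of mass $\frac14$.

For general $\rho$, apply this to $(1-\varepsilon)\rho+\varepsilon$ and let $\varepsilon\to0$ along a subsequence. The lengths of the four arcs stay bounded below because $\rho$ is integrable. So the limit points have the same properties.

Let $\tau$ be the M\"obius map sending $1,i,-1$ to $x_0,x_1,x_2$. Then $y=\tau^{-1}(x_3)$ lies on the lower half circle. Invariance of the cross ratio gives $|y+1|=|y-1|$, so $y=-i$.
\end{proof}

In the balanced position the nearest extremizer need not be a constant. The next lemma shows that a nonzero first Fourier coefficient forces some extremizer to be closer than every constant, by a definite amount.

\begin{lem}[Gradient estimate]\label{l-grad}
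For $f\in L^q(\Sp^1)$,
\[2\lambda(1)|\hat f(1)|^2\le\frac{2(4-s^2)}{1-s^2}\,\big(m(f)^2-\hat f(0)^2\big).\]
\end{lem}
\begin{proof}
Give the unit disc the metric $4|d\xi|^2/(1-|\xi|^2)^2$ of curvature $-1$. As a function of $\xi$, the Poisson kernel $J_\xi$ is harmonic and satisfies $|\nabla J_\xi|=J_\xi$. Hence $u=u_f$ solves
\[\Delta u=-\nu u,\qquad\nu=\frac1{pq}=\frac{1-s^2}4 .\]
Both $|u|$ and $|\nabla u|$ are at most $\int|f|J_\xi^{1/p}$. This tends to $0$ as $|\xi|\to1$, because $J_\xi^{1/p}\to0$ weakly in $L^p$.

Assume that $m(f)<1$, and put $w=1-u^2$. We claim that
\begin{equation}\label{claim}
\mu:=\sup\Big(\frac{|\nabla u|^2}w-\frac w4\Big)\le\nu+\frac12 .
\end{equation}
Suppose not. Then the supremum is attained in the disc. At that point
\[P=|\nabla u|^2-\mu w-\tfrac14w^2\]
takes its maximum value $0$, and $\nabla u\ne0$. Put $y=\mu-\nu+\frac w2$ there. The equation $\nabla P=0$ says that $\nabla u$ is an eigenvector of the Hessian of $u$, with eigenvalue $-(y+\nu)u$. As the trace is $-\nu u$, the other eigenvalue is $yu$. Bochner's formula and the chain rule give
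\begin{align*}
\tfrac12\Delta|\nabla u|^2&=\big((y+\nu)^2+y^2\big)u^2-(1+\nu)|\nabla u|^2,\\
\tfrac12\Delta\big(\mu w+\tfrac14w^2\big)&=\nu(y+\nu)u^2+(u^2-y-\nu)|\nabla u|^2 .
\end{align*}
Therefore
\[\tfrac12\Delta P=y(2y+\nu)u^2+(y-1-u^2)|\nabla u|^2 .\]
Our supposition gives $y>\frac{1+w}2=1-\frac{u^2}2$. It follows that $y-1-u^2>-\frac32u^2$, that $y>w$, and that $y>\nu$. Also $0<|\nabla u|^2=w(\mu+\frac w4)\le y(y+\nu)$. Hence
\[\tfrac12\Delta P>y(2y+\nu)u^2-\tfrac32y(y+\nu)u^2=\tfrac12y(y-\nu)u^2\ge0,\]
which is impossible at a maximum. This proves \eqref{claim}.

Since $w\le1$, we get $|\nabla u|^2\le(\nu+\frac34)(1-u^2)$. For general $f$, apply this to $f/M$ and let $M\downarrow m(f)$:
\[|\nabla u_f|^2\le\frac{4-s^2}4\,\big(m(f)^2-u_f^2\big).\]
Finally, $J_\xi(e^{i\theta})=1+2\re(\xi e^{-i\theta})+O(|\xi|^2)$ gives $u_f(0)=\hat f(0)$ and $|\nabla u_f(0)|=\frac{1+s}2|\hat f(1)|$. As $\lambda(1)=\frac{1+s}{1-s}$, the lemma follows.
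\end{proof}

\begin{lem}[The gain at each frequency]\label{l-ratio}
Let $r_k=\lambda(k/2)/\lambda(k)$. Then $1>r_1>r_2>r_3>\cdots$, and
\[r_2=\frac{3-s}{3+s},\qquad 1-\frac{r_2}{r_1}\le\frac7{100}\,s(1-s^2).\]
\end{lem}
\begin{proof}
The value of $r_2$ is read off from \eqref{lambda}. Let $\sigma(t)=\sinh(st)/\sinh t$. Because $x\coth x$ is increasing, $\sigma$ decreases strictly on $(0,\infty)$, starting from $\sigma(0+)=s$. Gauss's integral for the digamma function gives $(\log\lambda)'(x)=2\int_0^\infty e^{-2xt}\sigma(t)\,dt$. Integrating from $k/2$ to $k$ and rescaling $t$,
\[\log r_k=-\int_0^\infty\frac{e^{-t}-e^{-2t}}t\,\sigma(t/k)\,dt .\]
This is negative and strictly decreasing in $k$.

Next, $\cosh x-\cosh sx=\int_s^1x\sinh(vx)\,dv\le\frac{1-s^2}2\,x\sinh x$ for $x>0$. Thus
\[\sigma(t/2)-\sigma(t)=\sigma(t/2)\Big(1-\frac{\cosh(st/2)}{\cosh(t/2)}\Big)\le\frac{s(1-s^2)}4\,t\tanh\frac t2 .\]
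Substituting $y=e^{-t}$, we find
\[1-\frac{r_2}{r_1}\le\log\frac{r_1}{r_2}\le\frac{s(1-s^2)}4\int_0^1\frac{(1-y)^2}{1+y}\,dy=\Big(\log2-\frac58\Big)s(1-s^2),\]
and $\log2-\frac58=0.0681\ldots$
\end{proof}

The last lemma is needed only for test functions. It holds on the sphere of $\mathbb C^N$ for every $N\ge1$ and every $1<p\le2$.

\begin{lem}[Even perturbations]\label{l-even}
If $\varphi(-\zeta)=\varphi(\zeta)$, $\int\varphi=0$ and $|\varphi|_\infty$ is small enough, then $m(1+\varphi)=1$.
\end{lem}
\begin{proof}
Since $\int J_\xi=1$, we have $0<u_1(\xi)<1$ for $\xi\ne0$, and $u_1(\xi)=1-\frac1{2pq}\int(J_\xi-1)^2+O(|\xi|^3)$ near $0$. Also $u_1\to0$ as $|\xi|\to1$. Hence $u_1(\xi)\le1-c|\xi|^2$ on the whole ball, for some $c>0$. The function $u_\varphi$ is even and vanishes at $0$. It is bounded by $|\varphi|_\infty$, and its second derivatives are $O(|\varphi|_\infty)$ for $|\xi|\le\frac12$. So $|u_\varphi(\xi)|\le C|\varphi|_\infty|\xi|^2$, and $|u_1+u_\varphi|\le1$ when $C|\varphi|_\infty\le c$. Equality holds at $\xi=0$.
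\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fs}]
Let $f\neq0$. By Lemma \ref{l-bal} and conformal invariance we may assume that $|f|^q$ is balanced. Put
\[e_k=2\lambda(k)|\hat f(k)|^2\quad(k\ge1),\qquad\delta=m(f)^2-\hat f(0)^2\ge0 .\]
By \eqref{dist} and Proposition \ref{p-half},
\begin{equation}\label{two}
d^2(f,\M)=\sum_{k\ge1}e_k-\delta,\qquad\norm f_*^2-|f|_q^2\ge\sum_{k\ge1}(1-r_k)e_k .
\end{equation}
We have $1-r_2=\frac{2s}{3+s}$ and $(4-s^2)(3+s)\le12+4s-3s^2\le\frac{40}3$. So Lemmas \ref{l-grad} and \ref{l-ratio} give
\begin{equation}\label{first}
\Big(1-\frac{r_2}{r_1}\Big)e_1\le\frac7{100}(4-s^2)(3+s)(1-r_2)\,\delta\le\frac{14}{15}(1-r_2)\,\delta .
\end{equation}
Note that \eqref{first} does not use the balancing. Since $r_1-r_2\le1-r_2/r_1$, we conclude that
\begin{align*}
\norm f_*^2-|f|_q^2-(1-r_2)\,d^2(f,\M)
&\ge(1-r_2)\delta-(r_1-r_2)e_1+\sum_{k\ge3}(r_2-r_k)e_k\\
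&\ge\frac{1-r_2}{15}\,\delta+(r_2-r_3)\sum_{k\ge3}e_k\ \ge\ 0 .
\end{align*}
This is \eqref{main}.

Suppose that equality holds. Then $\delta=0$ and $e_k=0$ for $k\ge3$, and $e_1=0$ by \eqref{first}. So $f(\theta)=F(2\theta)$ for a trigonometric polynomial $F$ of degree at most one. Equality must also hold in \eqref{half}, and this reads $|F|_q=\norm F_*$. Hence $F=cJ_\xi^{1/q}$. For $\xi\ne0$ no Fourier coefficient of $J_\xi^{1/q}$ vanishes, as one sees by multiplying the binomial series of $(1-|\xi|e^{\pm i\theta})^{-1/q}$. Thus $\xi=0$ and $f$ is constant.

For sharpness take $f=1+\varepsilon\cos2\theta$ with $\varepsilon\to0$. By Lemma \ref{l-even}, $d^2(f,\M)=\lambda(2)\varepsilon^2/2$. Since $q-1=\lambda(1)$, the left side of \eqref{main} is $(\lambda(2)-\lambda(1))\varepsilon^2/2+O(\varepsilon^3)$. The quotient tends to $1-r_2$.
\end{proof}

\subsection{Proof of Sharp HLS and Log-Sobolev Stability}
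\begin{proof}[Proof of Theorem \ref{t-hls}]
We may assume that $g\ne0$ and that $|g|^p$ is balanced. Let $f=\A^{-1}g$, and define $e_k$ and $\delta$ from $f$ as above. Then $\norm g_{-*}=\norm f_*$ and $d_-^2(g,\M_-)=d^2(f,\M)=\sum_ke_k-\delta$. By Proposition \ref{p-half},
\[|g|_p^2-\norm g_{-*}^2\ge\sum_{k\ge1}\Big(\frac1{r_k}-1\Big)e_k .\]
As $\frac1{r_2}-1=\frac{2s}{3-s}$, the difference of the two sides in the theorem is at least
\[\frac1{r_2}\Big[(1-r_2)\delta-\Big(1-\frac{r_2}{r_1}\Big)e_1\Big]+\sum_{k\ge3}\Big(\frac1{r_k}-\frac1{r_2}\Big)e_k .\]
This is nonnegative by \eqref{first}. As before, equality forces $g(\theta)=G(2\theta)$, where $G$ has degree at most one and $|G|_p=\norm G_{-*}$. So $G$ is constant. The functions $g=1+\varepsilon\cos2\theta$ show sharpness, by Lemma \ref{l-even} and the identity $p-1=1/\lambda(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-log}]
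Let $f$ be a trigonometric polynomial, and let $s\to0$. We have
\[\lambda(k)=\prod_{j=1}^k\frac{2j-1+s}{2j-1-s}=1+s\ell_k+O(s^2),\qquad
|f|_q^2=|f|_2^2+s\int f^2\log\frac{f^2}{|f|_2^2}+o(s).\]
Since $\sup_{t\ge0}|t^{1/p}-t^{1/2}|/(1+t)\to0$, we also have $J_\xi^{1/p}\to J_\xi^{1/2}$ in $L^1$, uniformly in $\xi$. So by \eqref{dist},
\[d^2(f,\M)\to|f|_2^2-\sup_\xi\Big(\int fJ_\xi^{1/2}\Big)^2=\inf_{c,\xi}\big|f-cJ_\xi^{1/2}\big|_2^2 .\]
Dividing \eqref{main} by $s$ proves the inequality for $f$. The general case follows by taking partial Fourier sums and using Fatou's lemma. For $f=1+\varepsilon\cos2\theta$ the left side is $(\ell_2-2)\varepsilon^2/2+O(\varepsilon^3)$, and the infimum is $\varepsilon^2/2$ by Lemma \ref{l-even}. As $\ell_2-2=\frac23$, the constant is sharp.
\end{proof}

\subsection{Proof of the Results on the Heisenberg Group}
\begin{proof}[Proof of Theorem \ref{t-heis}]
We expand to fourth order, as K\"onig \cite{K3} did on the circle. In the notation \eqref{mu},
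\[A+B=N\ge2,\qquad0<A<\frac N2,\qquad q-1=\mu_1=\frac BA,\qquad1-\frac{\mu_1}{\mu_2}=\frac{2s}{Q+4+s}.\]
By Lemma \ref{l-even} it suffices to find an even function $\varphi$ of mean zero, with $|\varphi|_\infty$ arbitrarily small, such that
\[W(\varphi):=\frac{|1+\varphi|_q^2-1}{q-1}-\frac{\norm\varphi_*^2}{\mu_2}>0 .\]
Taylor's formula gives, up to an error $O(|\varphi|_\infty^5)$,
\[\frac{|1+\varphi|_q^2-1}{q-1}=\int\varphi^2+\frac{q-2}3\int\varphi^3+\frac{(q-2)(q-3)}{12}\int\varphi^4-\frac{(q-1)(q-2)}4\,|\varphi|_2^4 .\]

Let $Y=\zeta_1^2+\bar\zeta_1^2$ and $Y_2=\zeta_1^4+\bar\zeta_1^4$. Let $Y_1$ be the orthogonal projection of $Y^2$ onto the line spanned by $|\zeta_1|^2-\frac1N\in\mathcal H_{1,1}$. Then $\int Y^3=0$ and $\int Y^2Y_i=|Y_i|_2^2$. From $\int|\zeta_1|^{2j}=j!/(N)_j$ we get
\[|Y|_2^2=\frac4{N(N+1)},\qquad\int Y^4=3|Y_2|_2^2=\frac{144}{(N)_4},\qquad|Y_1|_2^2=\frac{64(N-1)}{N^2(N+1)(N+2)^2}.\]
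The eigenvalues of $\A$ on $Y$, $Y_1$, $Y_2$ are $\mu_2$, $\mu_1^2$, $\mu_4$. Put
\[t_1=\frac{q-2}{\mu_1^2/\mu_2-1}=B+1,\qquad t_2=\frac{q-2}{\mu_4/\mu_2-1}=\frac{(A+2)(A+3)}{A(N+5)},\]
and take $\varphi=\varepsilon Y+\frac{\varepsilon^2}2(t_1Y_1+t_2Y_2)$. Then $W(\varphi)=\frac{q-2}4\,S\varepsilon^4+O(\varepsilon^5)$, where
\[S=t_1|Y_1|_2^2+t_2|Y_2|_2^2+\frac{q-3}3\int Y^4-(q-1)|Y|_2^4 .\]
Inserting the values above, $AN(N+1)S/16$ equals
\[T(A)=\frac{4(N-1)A(N+1-A)}{N(N+2)^2}+\frac{3\big(A^2-(3N+10)A+(N+2)(N+3)\big)}{(N+2)(N+3)(N+5)}-\frac{N-A}{N(N+1)}.\]
For $N\ge2$ this is a concave quadratic polynomial in $A$. At the endpoints,
\begin{align*}
T(0)&=\frac3{N+5}-\frac1{N+1}>0,\\
T(N/2)&=\frac{N-1}{N+2}+\frac{3(24-N^2)}{4(N+2)(N+3)(N+5)}-\frac1{2(N+1)}\ge\frac14-\frac1{16}-\frac16>0,
\end{align*}
where we used $(N+2)(N+3)(N+5)\ge12N^2$. Hence $S>0$.
\end{proof}
For $N=1$ the same formula gives $T(A)=A(A-1)/24<0$, in agreement with Theorem \ref{t-fs}.

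\begin{proof}[Proof of Corollary \ref{c-trace}]
Put $s'=(s-2n)/2\in(0,1)$, so that $\frac2{1-s'}=\frac4{Q-s}$. On the center the kernel $|u|^{s-Q}$ equals $|t|^{s'-1}$. So for $g\in C_c^\infty(\R)$, the norm of the measure $g(t)\,dt$ in the dual of $H^{s/2}$ is a fixed multiple of $\norm g_{\dot H^{-s'/2}(\R)}$. By duality, the trace map is a multiple of an isometry from the orthogonal complement $V$ of its kernel onto $\dot H^{s'/2}(\R)$. In particular $\M_{tr}$ is the subset of $V$ that corresponds to the extremizers on the line.

Write $f=v+h$ with $v\in V$ and $h\perp V$. The component $h$ adds $\norm h_{s/2}^2$ both to the remainder and to the squared distance. Theorem \ref{t-fs}, applied to the trace of $v$, now shows that the best constant is $\frac{2s'}{3+s'}=\frac{2(s-2n)}{s-2n+6}$.
\end{proof}

\subsection{Proof of the Comparisons Between Dual Remainders}
\begin{proof}[Proof of Theorem \ref{t-dual}]
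For $f$ as in \eqref{kappa} let $x=\norm f_*^2$ and $y=\norm{f^{q-1}}_{-*}^2$. Since $\int f\cdot f^{q-1}=1$, the Cauchy-Schwarz inequality gives $xy\ge1$. Hence
\[\frac{x-1}{1-y}\ge x .\]
If $\kappa=1$, then $x\to1$ along a minimizing sequence. By \cite[Theorem 2.1]{LZ}, $x-1\ge\alpha\,d^2(f,\M)$ with $\alpha>0$, so $d(f,\M)\to0$. But by \cite[Theorem 2.3]{LZ}, the quotient in \eqref{kappa} has lower limit $\frac{Q+4+s}{Q+4-s}>1$ as $d(f,\M)\to0$. This contradiction shows that $\kappa>1$.

For the upper bound let $F=J_\xi^{1/q}+J_{-\xi}^{1/q}$ and $|\xi|\to1$. The two densities concentrate at antipodal points. So $\int J_\xi^{1/p}J_{-\xi}^{1/q}\to0$, and $F^{q-1}-J_\xi^{1/p}-J_{-\xi}^{1/p}\to0$ in $L^p$. Thus $\norm F_*^2$, $|F|_q^q$ and $\norm{F^{q-1}}_{-*}^2$ all tend to $2$. For $f=F/|F|_q$ we get $x\to2^{s/Q}$ and $y\to2^{-s/Q}$, whence $\kappa\le2^{s/Q}$. Finally, as $Q\ge4$,
\[\log\frac{Q+4+s}{Q+4-s}>\frac{2s}{Q+4}\ge\frac sQ>\frac sQ\log2 .\qedhere\]
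\end{proof}

\begin{proof}[Proof of Theorem \ref{t-end}]
We have to show that $\kappa_0\le1$. Fix a unit vector $e$, and for $0<t<1$ put
\[h_\pm=-N\log D(\cdot,\pm te),\qquad h=h_++h_-,\qquad L=-N\log(1-t^2).\]
These functions are admissible and bounded in $L^1$, and $2h_\pm=\log J_{\pm te}+L$. We test with $\gamma h$ for a fixed $\gamma>1$. Below, $O(1)$ refers to $t\to1$. Let $S_\pm$ be the hemisphere centered at $\pm e$. On $S_\mp$ we have $1\le D(\cdot,\pm te)\le2$.

\emph{The BO remainder.} The equality $R_{BO}(2h_\pm)=0$ gives $\int h_\pm\B h_\pm=\frac L2+O(1)$. The first variation of $R_{BO}$ vanishes at $2h_-$, so
\[2\int h_+\B h_-=\int(J_{-te}-1)\,h_+=O(1).\]
Here we used that $h_+$ is bounded on $S_-$ and that $J_{-te}\le1$ on $S_+$. Thus $\int h\B h=L+O(1)$.

The quantity $D(\zeta,te)$ is comparable to $1-t+D(\zeta,e)$, and the set $\{D(\cdot,e)<r\}$ has measure comparable to $r^N$ for $r\le1$. So for every $\gamma>1$,
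\[\Lambda(\gamma):=\log\int e^{\gamma h}=(\gamma-1)L+O(1).\]
For $f=\gamma h-\Lambda(\gamma)$ we obtain $\int e^f=1$ and
\begin{equation}\label{bo}
R_{BO}(f)=\frac{1+(\gamma-1)^2}2\,L+O(1).
\end{equation}

\emph{The log-HLS remainder.} Let $\rho=e^f$. Since $\Lambda$ is convex, comparison with a fixed $\gamma'\in(1,\gamma)$ gives $\Lambda'(\gamma)\ge L-O(1)$. Hence
\[\int\rho\log\rho=\gamma\Lambda'(\gamma)-\Lambda(\gamma)\ge L-O(1).\]
As $\rho$ is even, the functions $\rho_\pm=2\rho\,\mathbf 1_{S_\pm}$ are probability densities, and
\[\mathcal E(\rho,\rho)=\tfrac12\mathcal E(\rho_+,\rho_+)+\tfrac12\mathcal E(\rho_+,\rho_-).\]
The log-HLS inequality gives $\mathcal E(\rho_+,\rho_+)\le\int\rho\log\rho+\log2$.

The cross term is bounded above uniformly in $t$. Indeed, let $\zeta\in S_+$ and $\eta\in S_-$. Either both points lie in the band $|\re\zeta\cdot\bar e|\le\frac12$, where $\rho$ is uniformly bounded, or $|\zeta-\eta|\ge\frac12$, and then $D(\zeta,\eta)\ge\frac18$. Consequently
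\[R_{LH}(\rho)\ge\frac12\int\rho\log\rho-O(1)\ge\frac L2-O(1).\]
Comparing with \eqref{bo} and letting $t\to1$, we get $\kappa_0\le1+(\gamma-1)^2$. Now let $\gamma\downarrow1$.
\end{proof}

\end{document}
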